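\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\MA{\mathop{\rm MA}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}
\def\ddb{i\partial\bar\partial}
\def\eq#1{(\ref{#1})}
\begin{document}

\title{Calabi-Yau metrics for exotic complex structures on $\R^6$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A {\it complete Calabi-Yau $m$-fold} is a complex $m$-manifold $X$ with a nowhere vanishing holomorphic $m$-form $\Omega$ and a complete K\"ahler metric whose volume form is a constant multiple of $\Omega\wedge\bar\Omega$. Such a metric is Ricci-flat. It has {\it Euclidean volume growth} if balls of radius $r$ have volume at least $cr^{2m}$ for some $c>0$. The pointed Gromov-Hausdorff limits obtained by scaling the metric down are then called {\it tangent cones at infinity}.

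Suppose that $X$ has Euclidean volume growth and is diffeomorphic to $\R^{2m}$. Must $X$ be biholomorphic to $\C^m$? This is clear when $m=1$. It is also true when $m=2$, because $X$ is then an ALE space \cite{ChNa}, and Kronheimer's classification \cite{Kron} shows that it is flat. If Ricci-flatness is replaced by nonnegative bisectional curvature, the answer is yes in all dimensions, by a theorem of Liu \cite{Liu}. For $m\ge3$ there are nonflat examples diffeomorphic to $\R^{2m}$, found by Li \cite{Li}, Conlon and Rochon \cite{CoRo} and Sz\'ekelyhidi \cite{Szek}, but in these the complex manifold is $\C^m$ itself.

We shall show that the answer is no when $m=3$, the lowest dimension in which it can fail. Let $n\ge3$ be odd, and define
\begin{equation}
X=\bigl\{(x,y,z,w)\in\C^4:z^2=y(x^2-w^n)+x\bigr\}.
\label{Xdef}
\end{equation}
We prove that {\it $X$ is diffeomorphic to $\R^6$, is not biholomorphic to $\C^3$, and carries a complete Calabi-Yau metric with Euclidean volume growth and holonomy $SU(3)$}. The tangent cone at infinity is the flat orbifold $\C^3/G$, where $G$ is dihedral of order $2n$. These statements are Theorems \ref{topthm}, \ref{metthm} and \ref{holthm}.

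The varieties \eq{Xdef} belong to the family of contractible threefolds of Koras and Russell \cite{KoRu}, which Kaliman and Makar-Limanov \cite{KaML} distinguished from $\C^3$ as {\it algebraic} varieties. Their invariant is defined using algebraic group actions, and does not rule out a biholomorphism. Other exotic structures on affine spaces are surveyed by Zaidenberg \cite{Zaid}.

Three features of \eq{Xdef} are responsible for our results. Firstly, $X$ is a smoothing of $\C^3/G$, and along each of the two singular curves of $\C^3/G$ it looks like a family of ALE spaces. These families have monodromy twisted by the Weyl group, and the homology that a crepant resolution would have is absent. The effect of such twisting on the topology of a desingularization was identified by Joyce \cite{Joyc}.

Secondly, the ALE spaces {\it shrink} as we go to infinity. So the natural approximate metric cannot be expected to have bounded geometry, and the usual approach through Tian and Yau \cite{TiYa} does not apply directly. On the other hand, the shrinking makes the approximation so accurate that the maximum principle is enough. We obtain our metric as a limit of the K\"ahler-Einstein metrics of Cheng and Yau \cite{ChYa}. Metrics on other affine 3-folds with singular tangent cones were found by Chiu, Conlon and Rochon \cite{CCR}. The recent preprint \cite{Presc} addresses existence for general singular cones, and may give another route to this step; we do not use it.

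Thirdly, the equation of $X$ implies
\begin{equation}
(2xy+1)^2-4yz^2=1+4y^2w^n,
\label{conic}
\end{equation}
and the function $y^2w^n$ cannot have a {\it simple zero} on any holomorphic curve. We use this to find a totally real immersion of $S^1\times S^2$ in $X$ to which no holomorphic half-plane can be attached. The argument of Gromov \cite{Grom} and Alexander \cite{Alex} shows that this is impossible in $\C^3$. The strategy of detecting an exotic structure by a submanifold which bounds no discs is due to Seidel and Smith \cite{SeSm}, who used an embedded Lagrangian torus.

In \S2 we write down a K\"ahler potential for families of ALE spaces, and in \S3 we prove an existence theorem for Calabi-Yau metrics. These are applied to $X$ in \S4. The complex structure of $X$ is studied in \S5, which does not depend on \S2 or \S3, and \S6 contains some questions.

\section{Families of ALE spaces}

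If $\phi$ is a real function on a 3-fold with holomorphic volume form $\Omega$, write $\MA(\phi)$ for the determinant of the complex Hessian of $\phi$, in coordinates with $\Omega=dz_1\wedge dz_2\wedge dz_3$. We identify $\ddb\phi$ with this Hessian. Thus the flat potential $\phi=|z|^2$ on $\C^3$ satisfies
\begin{equation}
\MA(\phi)=1\quad\text{and}\quad|\partial\phi|^2=\phi,
\label{flat}
\end{equation}
where the norm is that of $\ddb\phi$. Our aim in this section is to solve \eq{flat} approximately on a family of smoothings of $\C^2/\Z_k$. The fibres will carry Gibbons-Hawking metrics \cite{GiHa}, which we describe as quotients, following \cite{HKLR}.

Let $k\ge2$, and give $\C^{2k}$ coordinates $(\alpha_j,\beta_j)$ and the potential $K=\frac1k\sum_j(|\alpha_j|^2+|\beta_j|^2)$. The torus $T^{k-1}$ acts by $(\alpha_j,\beta_j)\mapsto(c_j\alpha_j,c_j^{-1}\beta_j)$, where $\prod c_j=1$. The zero set of its moment map is the set where $|\alpha_j|^2-|\beta_j|^2$ is independent of $j$. The K\"ahler quotient is
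$$Z=\{pq=w_1\cdots w_k\},\quad\text{where}\quad p=\textstyle\prod\alpha_j,\quad q=\prod\beta_j,\quad w_j=\alpha_j\beta_j.$$
The function $K$ descends from the zero set to a continuous function on $Z$, and is a smooth potential for the quotient metric wherever the action is free. This is so if $(p,q)\ne0$, and also if at most one $w_j$ vanishes.

Put $\lambda_j=(|\alpha_j|^2+|\beta_j|^2)^{-1}$, so that $\lambda_j\le1/(2|w_j|)$. Then
$$|d\alpha_j|^2+|d\beta_j|^2=\lambda_j|dw_j|^2+\lambda_j^{-1}|\theta_j|^2,\quad\text{where}\quad\theta_j=\frac{d\alpha_j}{\alpha_j}-\frac{\lambda_j\bar\beta_j}{\alpha_j}\,dw_j.$$
The quotient metric is found by minimizing along the orbits of the complexified torus, that is, over the $\theta_j$ with $\theta=\sum\theta_j$ fixed. So where $p\ne0$ it is
\begin{equation}
\frac1k\Bigl(\sum_j\lambda_j|dw_j|^2+\frac{|\theta|^2}{\sum_j\lambda_j}\Bigr),
\label{quot}
\end{equation}
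and $\theta$ is $dp/p$ plus a combination of the $dw_j$.

Now let $s$ vary in a disc whose closure lies in $\C^*$, and put $a=cs^\nu$ with $c\in\C^*$ and $\nu\in\R$. Define
\begin{equation}
Y=\bigl\{(s,p,q,w):pq=w^k-a^k\bigr\},\qquad\Omega=\frac1k\,ds\wedge\frac{dp}p\wedge dw.
\label{Ydef}
\end{equation}
Embed $Y$ in $\C\times Z$ by $w_j=w-a_j$, where $a_j=e^{2\pi ij/k}a$. At most one $w_j$ vanishes, so $\Phi_Y=|s|^2+K$ is smooth and strictly plurisubharmonic on $Y$. It depends on $a$ only through $a^k$, and is unchanged when $p$ and $q$ are exchanged. Both errors in \eq{flat} will be controlled by
$$e=\min_{b\in\C}\frac1k\sum_j\lambda_j|a_j-b|^2.$$
Take $b=a_l$, where $a_l$ is a root nearest to $w$. Then $2|w_j|\ge|a_j-a_l|$, and so $e\le\frac1k\sum_j|a_j-a_l|\le2|a|$.

By continuity it is enough to calculate where $p\ne0$. Substitute $dw_j=dw-\nu a_j\,ds/s$ in \eq{quot}, add $|ds|^2$, and complete the square in $dw$. The determinant in the coframe $(ds,dw,\theta)$ is $k^{-2}(1+\nu^2e/|s|^2)$. Hence $\MA(\Phi_Y)=1+\nu^2e/|s|^2$.

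On $\C\times Z$ the $(1,0)$-gradient of $|s|^2+K$ is the Euler field $E$, and $|E|^2=|s|^2+K$. Therefore $\Phi_Y-|\partial\Phi_Y|^2$ is the squared distance from $E$ to $T^{1,0}Y$. Now $ds(E)=s$ and $dw_j(E)=2w-2a_j$. Consider the vector tangent to $Y$ with $ds=s$, $dw=2w+b$ and $\theta=\theta(E)$. It differs from $E$ only in the components $dw_j$, by $b-(\nu-2)a_j$. So the squared distance is at most $(\nu-2)^2e$.

The functions $p,q$ and $w=\frac1k\sum w_j$ come from polynomials on $\C^{2k}$, so their differentials are bounded wherever $K$ is. Finally, where $p\ne0$ the function $K$ is smooth in $(p,w,a)$, including at $a=0$. It is invariant under $a\mapsto e^{2\pi i/k}a$, so its Taylor series at $a=0$ has no terms linear in $a$ or $\bar a$. At $a=0$ we may write $(p,q,w)=(\alpha^k,\beta^k,\alpha\beta)$, and then $K=|\alpha|^2+|\beta|^2$. Thus we have:

\begin{prop} The potential $\Phi_Y$ satisfies
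$$0\le\MA(\Phi_Y)-1\le2\nu^2|a|/|s|^2\quad\text{and}\quad0\le\Phi_Y-|\partial\Phi_Y|^2\le2(\nu-2)^2|a|.$$
On bounded sets, the norms of $ds,dp,dq,dw$ are bounded uniformly as $c\rightarrow0$. On compact sets of the coordinates $(s,p,w)$ with $p\ne0$, the function $\Phi_Y$ differs in $C^2$ by $O(|c|^2)$ from the flat potential of $\C\times\C^2/\Z_k$. The same holds with $q$ in place of $p$.
\label{aleprop}
\end{prop}

\section{Solving the Monge-Amp\`ere equation}

In this section $X$ is any closed complex 3-dimensional submanifold of $\C^N$ with a holomorphic volume form $\Omega$. Let $\Phi\ge1$ be a smooth, strictly plurisubharmonic exhaustion function on $X$. Suppose that for some $C_0\ge1$ and $\delta\in(0,\frac12]$ we have
\begin{equation}
\bigl|\log\MA(\Phi)\bigr|\le C_0\Phi^{-1-\delta},\qquad\bigl||\partial\Phi|^2-\Phi\bigr|\le C_0\Phi^{-\delta},\qquad\ddb\Phi\ge h|_X,
\label{hyp}
\end{equation}
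where $h$ is a complete Hermitian metric on $\C^N$ with bounded Chern curvature. We shall correct $\Phi$ to the potential of a Calabi-Yau metric.

We use two known results. The first is due to Cheng and Yau \cite[\S1 and \S4]{ChYa}. Let $D=\{\varrho<0\}$ be a relatively compact domain, where $\varrho$ is smooth and strictly plurisubharmonic near $\overline D$, and $d\varrho\ne0$ on $\partial D$. Let $\omega'$ be a positive multiple of $-\ddb\log(-\varrho)$. Then $\omega'$ is complete with bounded geometry. For each $\mu>0$ and $f\in C^\infty(\overline D)$ there is a bounded smooth solution of $(\omega'+\ddb u)^3=e^{\mu u-f}\omega'^3$ with $\omega'+\ddb u$ uniformly equivalent to $\omega'$.

The second is the Omori-Yau maximum principle \cite{Omor,Yau}. If a $C^2$ function on a complete manifold with sectional curvature bounded below is bounded above, then it has a maximizing sequence along which its Hessian is at most $o(1)$. If only the Ricci curvature is bounded below, the same holds for the Laplacian.

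\subsection{K\"ahler-Einstein metrics on large domains}

Let $R\ge3C_0$ be large. The constants $C_1,C_2,C_3$ below do not depend on $R$. By \eq{hyp}, $R$ is a regular value of $\Phi$. On $D_R=\{\Phi<R\}$ define
$$F=-R\log(1-\Phi/R)\quad\text{and}\quad\omega_R=\ddb F.$$
Then $F\ge\Phi$ and $\omega_R\ge\ddb\Phi$. Writing $b=|\partial\Phi|^2-\Phi$, a direct calculation gives
$$\MA(F)=e^{4F/R+f_R},\qquad f_R=\log\MA(\Phi)+\log(1+b/R),$$
and
\begin{equation}
|\partial F|^2_{\omega_R}=\frac{|\partial\Phi|^2}{1+b/R}\le\tfrac32(F+C_0).
\label{gradF}
\end{equation}
As $f_R$ is smooth on $\overline D_R$, there is a bounded function $u_R$ on $D_R$ with
\begin{equation}
\MA(F+u_R)=e^{4(F+u_R)/R},
\label{KE}
\end{equation}
such that $\tilde\omega_R=\ddb(F+u_R)$ is uniformly equivalent to $\omega_R$, with a constant that may depend on $R$.

We shall bound $u_R$ using barriers. Put $\tau=(F+C_0)^{-1-\delta}\le1$. Since $\Phi<R$, equation \eq{hyp} gives $f_R=O(\Phi^{-1-\delta})$. At each point either $\Phi\ge R/2$ or $F\le2\Phi$, so that
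\begin{equation}
|f_R|\le C_1\tau+C_1/R.
\label{fR}
\end{equation}
Choose $A\ge C_1$ with $\log(1+A/4)\ge C_1$, and regard $\kappa=A\tau$ as a function of $F\in[1,\infty)$. By \eq{gradF} we have $0\le-\kappa'|\partial F|^2\le\frac94\kappa$. For any $C^2$ function $\chi$,
$$\frac{\MA(\chi(F))}{\MA(F)}=\chi'^{\,3}+\chi'^{\,2}\chi''|\partial F|^2.$$
Define $\chi_\pm$, up to additive constants, by
$$\chi_-'=(1+\kappa)^{1/3}\quad\text{and}\quad\chi_+'=\max(1-\kappa,0)^2.$$
For $\chi_-$ the ratio above is at least $1+\kappa/4\ge e^{C_1\tau}$, by concavity of the logarithm, and in particular $\chi_-(F)$ is strictly plurisubharmonic. For $\chi_+$ the ratio is zero if $\kappa\ge1$, and at most $(1-\kappa)^5(1+\frac72\kappa)$ if $\kappa<1$. In both cases it is at most $e^{-\kappa}\le e^{-C_1\tau}$.

The functions $\chi'_\pm-1$ are integrable on $[1,\infty)$. So we can fix the additive constants so that $v_\pm=\chi_\pm(F)-F$ satisfy $C_1\le\pm v_\pm\le C_2$. Then \eq{fR} gives
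\begin{equation}
\MA(F+v_-)\ge e^{4(F+v_-)/R},\qquad\MA(F+v_+)\le e^{4(F+v_+)/R}.
\label{barr}
\end{equation}

Apply the maximum principle for $\omega_R$ to the bounded function $v_--u_R$. Along a maximizing sequence we have $0<\ddb(F+v_-)\le(1+o(1))\tilde\omega_R$. Taking determinants and using \eq{KE} and \eq{barr}, we find that $\sup(v_--u_R)\le0$. Likewise, along a maximizing sequence for $u_R-v_+$ we have $\ddb(F+v_+)\ge(1-o(1))\tilde\omega_R$, so that $\sup(u_R-v_+)\le0$. Therefore
\begin{equation}
|u_R|\le C_2.
\label{C0}
\end{equation}

\subsection{The limit $R\rightarrow\infty$}

The metric $\tilde\omega_R$ is complete, with Ricci form $-\frac4R\tilde\omega_R$. Let $\Delta=\tr_{\tilde\omega_R}\ddb$ and $T=\tr_{\tilde\omega_R}(h|_X)$. The Chern-Lu inequality \cite{Yau} for the inclusion of $D_R$ in $(\C^N,h)$ says that
$$\Delta\log T\ge-4/R-BT,$$
where $B\ge0$ depends only on the curvature bound of $h$. Also $\Delta u_R=3-\tr_{\tilde\omega_R}\omega_R\le3-T$. Hence
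$$\Delta\bigl(\log T-(B+1)u_R\bigr)\ge T-3(B+1)-4/R.$$
The function in brackets is bounded above, as $\tilde\omega_R$ is equivalent to $\omega_R\ge h|_X$. By the maximum principle, it has a maximizing sequence on which $T\le3(B+1)+4/R+o(1)$. Together with \eq{C0}, this gives $T\le C_3$ everywhere, so that $\tilde\omega_R\ge C_3^{-1}h|_X$.

On each compact subset of $X$ we have $F\rightarrow\Phi$ as $R\rightarrow\infty$, and \eq{KE} bounds the determinant of $\tilde\omega_R$. So $\tilde\omega_R$ is bounded above and below there, uniformly in $R$. The Evans-Krylov estimate for the complex Monge-Amp\`ere equation \cite{Wang} and the Schauder estimates then give local bounds on all derivatives. A subsequence of the $u_R$ converges smoothly on compact sets, and we have proved:

\begin{thm} Suppose $X,\Omega,\Phi$ and $h$ satisfy \eq{hyp}. Then there is a bounded smooth function $u$ on $X$ such that $\MA(\Phi+u)=1$ and $\omega=\ddb(\Phi+u)\ge c\,h|_X$ for some $c>0$. In particular, $\omega$ is a complete Calabi-Yau metric.
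\label{exthm}
\end{thm}

\section{A contractible smoothing of $\C^3/G$}

From now on $n\ge3$ is odd and $X$ is the hypersurface \eq{Xdef}. It is nonsingular: if the $y$- and $z$-derivatives of its equation vanish at a point of $X$, then $x=0$ there, and the $x$-derivative is nonzero.

\subsection{The topology of $X$}

The function $y$ vanishes to first order along $D=\{y=0,\ x=z^2\}\cong\C^2$. Off $D$, choose a square root $s$ of $y$ and put
\begin{equation}
U=2xy+1+2sz,\qquad V=2xy+1-2sz.
\label{UV}
\end{equation}
By \eq{conic}, the equation of $X$ becomes $UV=1+4y^2w^n$. Let
$$M=\bigl\{(U,V,v)\in\C^3:UV=1+4v^n\bigr\}.$$
Then there is an unramified covering $\jmath:\C^*\times M\rightarrow X\setminus D$, given by
\begin{equation}
y=\sigma^{2n},\quad w=\sigma^{-4}v,\quad x=\frac{U+V-2}{4\sigma^{2n}},\quad z=\frac{U-V}{4\sigma^n},\qquad\sigma\in\C^*.
\label{cover}
\end{equation}
It shows that $y:X\setminus D\rightarrow\C^*$ is a fibre bundle with fibre $M$ and monodromy $(U,V,v)\mapsto(V,U,e^{-4\pi i/n}v)$.

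The surface $M$ retracts onto $\{|U|=|V|\}$. This is fibred by circles over the $v$-plane, and the circles collapse over the set $\mathcal R$ of roots of $1+4v^n$. So $M$ is homotopic to a wedge of $n-1$ two-spheres, and $H_2(M,\Z)\cong H_1(\C,\mathcal R;\Z)$ is the lattice of vectors in $\Z^{\mathcal R}$ with sum zero. Exchanging $U$ and $V$ reverses the circles. Hence the monodromy acts on $H_2(M,\Z)$ as $-\gamma$, where $\gamma$ is an $n$-cycle in the Weyl group $S_n$. As $n$ is odd,
$$\det(1+\gamma)=\prod_{j=1}^{n-1}\bigl(1+e^{2\pi ij/n}\bigr)=1.$$

By the Wang sequence, $X\setminus D$ has the integral homology of a circle. Its fundamental group is $\Z$, generated by a small loop around $D$, so $X$ is simply-connected. The group $H_j(X,X\setminus D)\cong H_{j-2}(D)$ is zero unless $j=2$, when it maps isomorphically to $H_1(X\setminus D)$. Thus $X$ is acyclic, and so contractible. By the theorem of Dimca and Ramanujam \cite{ChDi,Zaid}, a nonsingular contractible affine variety of dimension $m\ge3$ is diffeomorphic to $\R^{2m}$. We have recovered the following fact from \cite{KoRu}.

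\begin{thm} The manifold $X$ is diffeomorphic to $\R^6$.
\label{topthm}
\end{thm}

\subsection{The degeneration to $\C^3/G$}

For $t\ge0$ define
$$X_t=\bigl\{z^2=y(x^2-w^n)+tx\bigr\},\qquad\Omega_t=\frac{dy\wedge dx\wedge dw}{2nz}.$$
Then $X_1=X$. As $\Omega_t$ is a Poincar\'e residue, it is a holomorphic volume form on the nonsingular part of $X_t$. Give $x,y,z,w,t$ the weights $n,2,n+1,2,n+2$, and for $\lambda>0$ let $\delta_\lambda$ be the corresponding dilation of $\C^4$. It takes $X_t$ to $X_{\lambda^{n+2}t}$, and $\Omega_t$ has weight 3.

Let $G\subset SU(3)$ be the dihedral group of order $2n$ generated by
$$(s,\alpha,\beta)\mapsto(s,e^{2\pi i/n}\alpha,e^{-2\pi i/n}\beta)\quad\text{and}\quad(s,\alpha,\beta)\mapsto(-s,\beta,\alpha).$$
Its invariants
$$x=\tfrac12(\alpha^n+\beta^n),\quad y=s^2,\quad z=\tfrac12s(\alpha^n-\beta^n),\quad w=\alpha\beta$$
identify $\C^3/G$ with $X_0$, and $\Omega_0=ds\wedge d\alpha\wedge d\beta$. The singular set of $X_0$ is the union of the two curves
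$$\Gamma_1=\{x=z=w=0\}\quad\text{and}\quad\Gamma_2=\{y=z=0,\ x^2=w^n\}.$$
We claim that near each of them, away from the origin, $(X_t,\pm\Omega_t)$ is {\it exactly} of the form \eq{Ydef}.

Near $\Gamma_1$, put $s=\sqrt y$ and
$$p=x+\frac t{2y}+\frac zs,\qquad q=x+\frac t{2y}-\frac zs.$$
In these coordinates $X_t$ and $\Omega_t$ are given by
\begin{equation}
pq=w^n+\frac{t^2}{4s^4},\qquad\Omega_t=\frac1n\,ds\wedge\frac{dp}p\wedge dw.
\label{chart1}
\end{equation}
Changing the sign of $s$ exchanges $p$ and $q$. When $t=0$ we have $p=\alpha^n$ and $q=\beta^n$.

Near $\Gamma_2$, put $\xi=(\alpha+\beta)/\sqrt2$, $\eta=(\alpha-\beta)/\sqrt2$ and $P=\eta^2$. Then $x$, $w$ and $\mu=(\alpha^n-\beta^n)/(2\eta)$ are polynomials in $\xi$ and $P$, with
$$x^2-w^n=P\mu^2\quad\text{and}\quad dx\wedge dw=-\tfrac n2\,\mu\,d\xi\wedge dP.$$
When $P=0$, the functions $x$ and $\mu$ are nonzero multiples of $\xi^n$ and $\xi^{n-1}$, and $\xi$ parametrizes $\Gamma_2$ bijectively, since $n$ is odd. So on a dilation-invariant neighbourhood of $\Gamma_2\setminus\{0\}$ in $\C^4$ we may use $(\xi,P)$ as coordinates in place of $(x,w)$. Write $x/\mu^2=c_0\xi^{2-n}+P\ell$, where $c_0\ne0$ and $\ell(\xi,P)$ is holomorphic. Put $Q=y+t\ell$ and $W=z/\mu$. Then $X_t$ and $\Omega_t$ are given by
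\begin{equation}
PQ=W^2-c_0t\,\xi^{2-n},\qquad\Omega_t=-\frac12\,d\xi\wedge\frac{dP}P\wedge dW.
\label{chart2}
\end{equation}
When $t=0$ we have $(P,Q,W)=(\eta^2,s^2,s\eta)$. This proves the claim, with $k=n$ along $\Gamma_1$ and $k=2$ along $\Gamma_2$.

\subsection{The Calabi-Yau metric}

Let $\Phi^1,\Phi^2$ be the potentials of \S2 in the charts \eq{chart1} and \eq{chart2}. They are single-valued and of weight 2, and when $t=0$ both reduce to the flat potential $|s|^2+|\alpha|^2+|\beta|^2$. Let $\Phi^0$ be a smooth function of weight 2 on $\C^4\setminus(\Gamma_1\cup\Gamma_2)$ which restricts to the flat potential on $X_0$.

Choose dilation-invariant cutoff functions $\psi_1,\psi_2$ on $\C^4\setminus\{0\}$, with disjoint supports lying in the two charts, such that $\psi_j=1$ near $\Gamma_j\setminus\{0\}$. On $X_t\setminus\{0\}$ define
$$\Phi_t=\psi_1\Phi^1+\psi_2\Phi^2+(1-\psi_1-\psi_2)\Phi^0.$$
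Let $\rho>0$ be a smooth function of weight 1 on $\C^4\setminus\{0\}$. Define a Hermitian metric of weight 2 by $h_0=\sum_j\rho^{2-2d_j}|dx_j|^2$, where the $x_j$ are the four coordinates and the $d_j$ their weights.

We estimate $\Phi_t$ on $X_t\cap\{\frac12\le\rho\le2\}$, where $t=\lambda^{-n-2}$ and $\lambda$ is large. The parameter $a$ of \S2 has size $O(t^{2/n})$ in \eq{chart1} and $O(t^{1/2})$ in \eq{chart2}. Both $2(n+2)/n$ and $(n+2)/2$ exceed $2+1/n$. Hence
$$t+|a|=O(\lambda^{-2-1/n}).$$
On a fixed neighbourhood of $\Gamma_j$ we have $\Phi_t=\Phi^j$, and we use the first two statements of Proposition \ref{aleprop}. Outside these neighbourhoods $(X_t,\Omega_t)$ is a smooth family up to $t=0$. There $\Phi_t$ differs from the flat potential by $O(t+|a|^2)$ in $C^2$, by the last part of the Proposition, and we use \eq{flat}. In both regions, $\Phi_t$ is bounded above and below by positive constants, $\ddb\Phi_t\ge c\,h_0$, and
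$$\MA(\Phi_t)-1=O(\lambda^{-2-1/n}),\qquad|\partial\Phi_t|^2-\Phi_t=O(\lambda^{-2-1/n}).$$

Applying $\delta_\lambda$, we see that outside a compact subset of $X$ the function $\Phi_1$ is comparable to $\rho^2$, and satisfies $\ddb\Phi_1\ge c\,h_0$ and the first two inequalities of \eq{hyp}, with $\delta=1/(2n)$.

To extend it inwards, replace $\Phi_1$ by a regularized maximum of $\Phi_1$ and a large constant, and extend by that constant. The result is plurisubharmonic on $X$, and strictly so outside a compact set. Add a small multiple of $\psi\sum|x_j|^2$, where $\psi$ has compact support and equals 1 near this set. This gives a strictly plurisubharmonic exhaustion $\Phi\ge1$, equal to $\Phi_1$ near infinity.

Let $h$ be a small multiple of a Hermitian metric on $\C^4$ which equals $h_0$ for $\rho\ge1$. By homogeneity it is complete, with bounded curvature. Now \eq{hyp} holds, and Theorem \ref{exthm} gives a complete Calabi-Yau metric $\omega=\ddb(\Phi+u)$ on $X$, with $u$ bounded and $\omega\ge c\,h|_X$.

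\subsection{The tangent cone at infinity}

Use $\delta_\lambda$ to regard $\lambda^{-2}\omega$ as a Calabi-Yau metric $\omega_t$ on $X_t$, with $t=\lambda^{-n-2}$. Away from a shrinking neighbourhood of the origin it has potential $\Phi_t+O(\lambda^{-2})$, and $\omega_t\ge c\,h_0$. Let $X_0'$ be the nonsingular part of $X_0$. Near a compact subset of $X_0'$ this lower bound and the volume form give an upper bound too. So by the Evans-Krylov estimate, $\omega_t$ converges smoothly to the flat metric on compact subsets of $X_0'$.

Fix $o\in X$ and $q\in X_0'$. Choose points of $X_t$ converging to $q$, and let $q(\lambda)$ be the corresponding points of $X$. Smooth convergence along the dilation orbit of $q$ shows that $d(q(\lambda),q(\lambda'))=O(\lambda)$ for $\lambda\le\lambda'\le2\lambda$. Summing a geometric series, $d(o,q(\lambda))=O(\lambda)$. The ball of radius $\lambda$ about $q(\lambda)$ has volume at least $c\lambda^6$, again by smooth convergence. Therefore $\omega$ has Euclidean volume growth.

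Next we check that little volume lies near the singular set. In the model \eq{Ydef}, the region $|p|,|q|\le\epsilon$ has volume at most a constant times
$$\int_{\C}\log^+\frac{\epsilon^2}{|w^k-a^k|}\;i\,dw\wedge d\bar w,$$
which tends to zero with $\epsilon$, uniformly for $|a|\le1$. It follows that $X_t\cap\{\frac12\le\rho\le2\}$ has bounded volume as $t\rightarrow0$, and so $X\cap\{\rho\le r\}$ has volume $O(r^6)$ for $r\ge1$. Combining these estimates, each compact subset of $\Gamma_1\cup\Gamma_2$ has neighbourhoods in $\C^4$ which meet $X_t$ in arbitrarily small volume for all small $t$.

Let $\mathcal C$ be a tangent cone at infinity. Since $\omega\ge c\,h|_X$, the coordinate functions on $(X_t,\omega_t)$ are uniformly Lipschitz on balls of fixed radius about the base point. Passing to a subsequence, they converge to a continuous map $\pi:\mathcal C\rightarrow X_0$. Smooth convergence gives a locally isometric map $\iota:X_0'\rightarrow\mathcal C$ with $\pi\circ\iota={\rm id}$, whose image is $\pi^{-1}(X_0')$. This image is dense. Otherwise some balls of fixed radius in $X_t$ would approach $\Gamma_1\cup\Gamma_2$, and their volumes would tend to zero, contrary to Euclidean volume growth and the Bishop-Gromov inequality.

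The metric completion of $X_0'$ is $\C^3/G$. So $\iota$ extends to a 1-Lipschitz map $\C^3/G\rightarrow\mathcal C$, which is inverse to $\pi$ by continuity. The set $\iota(\Gamma_1\cup\Gamma_2)$ is closed, of Hausdorff dimension at most 2. Cheeger and Colding \cite[\S3]{ChCo} show that in a noncollapsed limit space, almost every pair of points is joined by a minimizing geodesic avoiding a given closed set of codimension greater than one. Hence $\pi$ is also 1-Lipschitz, and $\mathcal C$ is isometric to $\C^3/G$.

Finally, $X$ is simply-connected, so by the theorems of de Rham and Berger either $\omega$ has holonomy $SU(3)$, or $X$ splits off a flat factor $\C$. In the second case $\C^3/G$ would split too, which is impossible as $G$ fixes no nonzero vector. We collect our conclusions.

\begin{thm} The 3-fold $X$ carries a complete Calabi-Yau metric with holonomy $SU(3)$ and Euclidean volume growth. Its unique tangent cone at infinity is $\C^3/G$, where $G$ is dihedral of order $2n$.
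\label{metthm}
\end{thm}

\section{The complex structure of $X$}

Let $\Lambda$ be a compact, connected real $m$-manifold without boundary, and $\iota:\Lambda\rightarrow N$ a totally real immersion into a complex $m$-manifold. Write $\mathbb H$ for the open upper half-plane. An {\it attached half-plane} is a nonconstant $C^1$ map $f:\mathbb H\cup\R\rightarrow N$, holomorphic on $\mathbb H$ and with relatively compact image, such that $f|_\R=\iota\circ\gamma$ for some {\it continuous} $\gamma:\R\rightarrow\Lambda$. Thus the boundary may not jump between branches of the immersion. This notion depends only on the complex structure of $N$.

\subsection{Half-planes in $\C^m$}

We first show that attached half-planes always exist when $N=\C^m$. For embeddings this is Alexander's theorem \cite{Alex}, which is proved by Gromov's method \cite{Grom}, and discs on immersed submanifolds are studied in \cite{IvSh}. We go through the argument in order to obtain the continuous lift $\gamma$.

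Suppose there is no attached half-plane. Let $\mathbb D$ be the unit disc and fix $p_0\in\Lambda$. Consider pairs $(u,\gamma)$, where $u\in W^{2,4}(\mathbb D,\C^m)$ and $\gamma:\partial\mathbb D\rightarrow\Lambda$ is continuous, with $u|_{\partial\mathbb D}=\iota\circ\gamma$ and $\gamma(1)=p_0$. These form a separable Banach manifold. Let $\mathcal B$ be the component containing the constant pair. The map
$$\bar\partial:\mathcal B\longrightarrow W^{1,4}(\mathbb D,\C^m),\qquad(u,\gamma)\longmapsto\partial u/\partial\bar\zeta,$$
is smooth and Fredholm. As $\gamma$ is null-homotopic, the Riemann-Hilbert problem has Maslov index zero and Fredholm index $m$ \cite[App.~C]{McSa}, and the condition $\gamma(1)=p_0$ reduces the index to zero.

By our assumption, the only zero of $\bar\partial$ is the constant pair. The linearization there is injective, by Schwarz reflection, and so it is an isomorphism.

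We claim that $\bar\partial$ is proper. Suppose $\bar\partial u_j$ converges in $W^{1,4}$. The $u_j$ are uniformly bounded, by the maximum principle applied to $u_j$ minus the Cauchy transform of $\bar\partial u_j$. If $c_j=\max|du_j|$ is bounded then the $\gamma_j$ are uniformly Lipschitz, and a subsequence of $(u_j,\gamma_j)$ converges uniformly. On each short boundary arc the $\gamma_j$ then lie in an open set of $\Lambda$ on which $\iota$ is an embedding. So the elliptic estimates for totally real boundary conditions \cite[App.~B]{McSa} apply, and give convergence in $W^{2,4}$.

If instead $c_j\rightarrow\infty$, choose $\zeta_j$ with $|du_j(\zeta_j)|=c_j$, and put $f_j(\zeta)=u_j(\zeta_j+\zeta/c_j)$. Then $|df_j|\le1=|df_j(0)|$, the boundary lifts are uniformly Lipschitz, and $\bar\partial f_j\rightarrow0$ in $W^{1,4}_{\rm loc}$. By the same estimates, a subsequence converges in $C^1_{\rm loc}$ to a bounded, nonconstant holomorphic map on $\C$ or on a closed half-plane. The first case contradicts Liouville's theorem. In the second case the lifts converge too, and we get an attached half-plane. This proves the claim.

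Thus $\bar\partial$ is a proper Fredholm map of index zero, with degree 1 modulo 2, and so it is surjective. But Stokes' theorem bounds $\int_{\mathbb D}\bar\partial u$ in terms of $\max|\iota|$, so that large constant functions are not in the image. This contradiction proves:

\begin{prop} Every totally real immersion of a compact $m$-manifold without boundary in $\C^m$ has an attached half-plane.
\label{alexprop}
\end{prop}

\subsection{An immersion with no attached half-planes}

Let $M$ be the surface of \S4.1, and choose $v_0$ with $4v_0^n=-1$. The arc $v_0e^{2\pi i\tau/n}$, for $\tau\in[0,1]$, joins two adjacent roots of $1+4v^n$. Define
$$\Sigma=\bigl\{(U,V,v)\in M:v=v_0e^{2\pi i\tau/n},\ \tau\in[0,1],\ |U|=|V|\bigr\}.$$
Then $\tau:\Sigma\rightarrow[0,1]$ is continuous, and on $\Sigma$ we have
$$UV=1-e^{2\pi i\tau}=2\sin(\pi\tau)\,e^{i\pi(\tau-1/2)}.$$
Over $0<\tau<1$ the set $\Sigma$ is a family of circles over an arc in the $v$-plane, so it is smooth and totally real there. Near either end $(U,V)$ are coordinates on $M$, and $\Sigma$ is parametrized by $e^{i\vartheta}(\zeta,\bar\zeta)$ for small $\zeta\in\C$. Here $|\zeta|^2=2\sin\pi\tau$, and $\vartheta=\frac\pi2(\tau-\frac12)$ is a smooth function of $|\zeta|^2$. Hence $\Sigma$ is a smooth, totally real 2-sphere.

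Let $\Lambda=\{|\sigma|=1\}\times\Sigma$. The covering \eq{cover} restricts to a totally real immersion $\iota:\Lambda\rightarrow X$, along which
\begin{equation}
|y|=1,\qquad|w|=|v_0|,\qquad-4y^2w^n=e^{2\pi i\tau}.
\label{onL}
\end{equation}
Suppose $f$ is an attached half-plane, with lift $\gamma$. Regard $x,y,z,w$ as bounded holomorphic functions on $\mathbb H$, and put $g=-4y^2w^n$. By \eq{onL} and the maximum principle for bounded functions on a half-plane, $|y|\le1$, $|w|\le|v_0|$ and $|g|\le1$.

Suppose first that $g$ is not constant. Then $|g|<1$ on $\mathbb H$ and $|g|=1$ on $\R$, so the argument of $g$ is strictly increasing along $\R$, by the Hopf lemma. But $2\pi\,\tau\circ\gamma$ is a continuous choice of this argument, and takes values in $[0,2\pi]$. Being strictly increasing on $\R$, it can reach neither 0 nor $2\pi$. Thus $g\ne1$ on $\R$.

The function $\tilde g=i(1+g)/(1-g)$ is therefore continuous on $\mathbb H\cup\R$. Its imaginary part is a positive harmonic function on $\mathbb H$ which vanishes on $\R$, and so is a positive multiple of ${\rm Im}\,\zeta$. Hence $\tilde g$ is an affine automorphism of $\mathbb H$, and $g$ has a simple zero, at the point where $\tilde g=i$. This is impossible, because every zero of $y^2w^n$ has order at least two.

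So $g$ is a constant of modulus 1. This forces $|y|=1$ and $|w|=|v_0|$ throughout $\mathbb H$, so that $y$ and $w$ are constant. Fix a square root $s$ of $y$, and define $U,V$ by \eq{UV}. These are bounded holomorphic functions with $UV=1-g$, and on $\R$ both have modulus $|1-g|^{1/2}$. Then $|U|,|V|\le|1-g|^{1/2}$ on $\mathbb H$, and equality must hold. So $U$ and $V$ are constant, and hence so are $x$ and $z$. Thus $f$ is constant, a contradiction.

We have shown that $\iota:\Lambda\rightarrow X$ has no attached half-plane. Comparing with Proposition \ref{alexprop}, and using Theorems \ref{topthm} and \ref{metthm}, we obtain our main result.

\begin{thm} For each odd $n\ge3$, the 3-fold $X$ of \eq{Xdef} is not biholomorphic to $\C^3$. Thus a complete Calabi-Yau 3-fold with Euclidean volume growth can be diffeomorphic to $\R^6$ without being biholomorphic to $\C^3$.
\label{holthm}
\end{thm}

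\section{Some questions}

Our metrics have different tangent cones for different $n$, so no two of them are homothetic. However, \S5 only distinguishes each $X$ from $\C^3$. We do not know whether the 3-folds for different $n$ can be biholomorphic to each other.

A product of $r$ of our examples is a Calabi-Yau $3r$-fold with Euclidean volume growth, diffeomorphic to $\R^{6r}$. It is not biholomorphic to $\C^{3r}$, since the product of the immersions has no attached half-plane. But the method says nothing about $X\times\C$.

The best known Koras-Russell threefold is the Russell cubic $z^2=yx^2+x-w^3$. For this variety the right hand side of \eq{conic} becomes $1+4yw^3$. As $yw^3$ can have simple zeros, the argument of \S5.2 breaks down. Its natural cone at infinity is $z^2=yx^2-w^3$, which has a curve of $A_2$ singularities. If this cone carries a Calabi-Yau cone metric that is an orbifold metric along the curve, then it seems likely that \S2 and \S3 can be adapted to give a Calabi-Yau metric on the Russell cubic. We have not proved this.

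\end{document}
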